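\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\Gamma}

\title{Cowling's strip for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A strongly hyperbolic metric on a hyperbolic group determines boundary representations $\pi_z$, $0<\re z<1$. Boucher and \v{S}pakula made them uniformly bounded on Hilbert spaces when $|\re z-\frac12|<\frac1D$, where $D$ is the dimension of the boundary. We prove uniform boundedness on the whole strip for the Green metric of every finitely supported symmetric random walk on every non-elementary hyperbolic group, and for every closed Riemannian manifold of negative curvature. We also prove that every non-elementary hyperbolic group carries metrics for which the strip of Boucher and \v{S}pakula cannot be widened.

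The positive results rest on a description, in terms of linear automata, of the exponentially damped coefficients of all uniformly bounded representations of a hyperbolic group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Landscape}

Let $\G$ be a non-elementary hyperbolic group with boundary $Z$. A left-invariant strongly hyperbolic metric on $\G$ gives $Z$ a visual metric, of dimension $D$ say, and a Hausdorff probability measure $\nu$. The associated \emph{boundary representations} are
\begin{equation}\label{eq:pi}
\pi_z(g)f=\left(\tfrac{\mathrm{d}g_*\nu}{\mathrm{d}\nu}\right)^z\cdot f\circ g^{-1},\qquad z\in\mathbb C.
\end{equation}
They are unitary on $L^2(Z)$ when $\re z=\frac12$ (see \cite{BM}), and $\pi_0$ contains the trivial representation.

For simple Lie groups of rank one, Cowling \cite{Cow,ACD}, following Kunze and Stein \cite{KuSt}, found Hilbert norms that make these representations uniformly bounded throughout the strip $0<\re z<1$. This includes the parameters near the trivial representation at which Property~(T) rules out a unitary structure. Free groups have a parallel theory \cite{FTP,MZ,PS}. The first construction uses harmonic analysis on nilpotent groups, and the second uses the tree.

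Boucher and \v{S}pakula \cite{BS} set out to extend this picture to all hyperbolic groups. They showed that $\pi_z$ is uniformly bounded on the fractional Sobolev space $W^{s,2}(Z)$, with $s=D(\frac12-\re z)$, provided that
\begin{equation}\label{eq:range}
\max\left(0,\tfrac12-\tfrac1D\right)<\re z<\tfrac12 .
\end{equation}
The restriction is the condition $s<1$. It allows $z\to0$ only when $D\le2$, which excludes Property~(T). Their motivation was to approach the trivial representation (their Spectral conjecture) and, beyond that, Shalom's conjecture on proper uniformly Lipschitz affine actions on Hilbert space.

Several related results are known. Nishikawa \cite{Nis} proved Shalom's conjecture for $\mathrm{Sp}(n,1)$ using the edge of Cowling's strip. For general hyperbolic groups, Ozawa \cite{Oz} obtained the analogue of the strip for Schur multipliers, and Lafforgue \cite{Laf} built representations of polynomial growth. Gartland and Zheng \cite{GZ} constructed proper uniformly Lipschitz actions on $\ell^p$, reaching $p=2$ when the conformal dimension is below $2$. See \cite{BS2,BP} for other function spaces carrying $\pi_z$.

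This paper asks whether \eqref{eq:range} is a limitation of fractional Sobolev spaces or of the representations themselves. The answer depends on the metric.

\subsection{Results}

We call a metric $\rho$ on $\G$ \emph{admissible} if it is left-invariant, quasi-isometric to a word metric, and strongly hyperbolic with a specified parameter (Section~\ref{sec:prelim}). For $0<\re z<\frac12$, a \emph{uniform structure} for $\pi_z$ is a Hilbert space $H$ such that $H$ is continuously contained in $L^1(Z)$, contains the constant function $\one$, is $\pi_z$-invariant, and satisfies $\sup_g\|\pi_z(g)\|_{H\to H}<\infty$. The spaces $W^{s,2}(Z)$ are examples in the range \eqref{eq:range}.

Our main result extends Cowling's theorem to the two natural families of admissible metrics.

\begin{thm}\label{thm:strip}
Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $\G$ is any non-elementary hyperbolic group, and $\rho$ is the Green metric of a symmetric probability measure with finite generating support. Then $\nu$ is the harmonic measure.
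\item[(b)] $\G$ is the fundamental group of a closed smooth Riemannian manifold of negative curvature, and $\rho$ is the metric of an orbit in the universal cover. Then $\nu$ is the Patterson--Sullivan measure.
\end{enumerate}
Then for every $z$ with $0<\re z<\frac12$, the representation $\pi_z$ has a uniform structure $H_z$, which is densely and continuously contained in $L^2(Z)$.
\end{thm}

On $L^2(Z)$ we have $\pi_z(g)^*=\pi_{1-\bar z}(g^{-1})$. So $\pi_{1-\bar z}$ is uniformly bounded on the completion of $L^2(Z)$ in the norm dual to that of $H_z$, and the theorem covers the whole strip $0<\re z<1$.

Some hypothesis on the metric is necessary. In fact the theorem of Boucher and \v{S}pakula is optimal in its generality, on every group.

\begin{thm}\label{thm:sharp}
Every non-elementary hyperbolic group has admissible metrics, with $D$ arbitrarily large, such that $\pi_z$ has no uniform structure for any $z$ with $0<\re z<\frac12-\frac1D$.
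\end{thm}

Theorem~\ref{thm:strip} rests on a general result about uniformly bounded representations. Fix an ordered finite symmetric generating set $S\subset\G\setminus\{e\}$, with word length $|\cdot|$. Given bounded operators $(T_s)_{s\in S}$ on a Hilbert space $E$, put $T_g=T_{s_n}\cdots T_{s_1}$, where $s_1\cdots s_n$ is the shortlex normal form of $g$. We call $(E,T)$ a \emph{damped automaton} if $\|T_g\|\le C\theta^{|g|}$ for some $C$ and some $\theta<1$. The $T_s$ need not satisfy any relation of $\G$.

\begin{thm}\label{thm:automata}
For a function $\phi$ on a hyperbolic group $\G$, the following are equivalent.
\begin{enumerate}
\item[(i)] For some $r>1$, the function $r^{|g|}\phi(g)$ is a coefficient of a uniformly bounded representation of $\G$ on a Hilbert space.
\item[(ii)] $\phi(g)=\langle T_gv,v'\rangle$ for some damped automaton $(E,T)$ and some $v,v'\in E$.
\end{enumerate}
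\end{thm}

Finally, the spaces in Theorem~\ref{thm:strip}(a) approach the trivial representation. This is the Hilbert space version of \cite[Theorem 3]{BS}. It shows that the boundary representations themselves satisfy the Spectral conjecture \cite[Conjecture 1]{BS}.

\begin{cor}\label{cor:spectral}
For a Green metric and real $z\in(0,\frac14]$, the spaces $H_z$ can be chosen without non-zero invariant vectors and such that, for each $g\in\G$,
\[
\sup_{0<z\le1/4}\|\pi_z(g)\|_{H_z\to H_z}<\infty,\qquad
\lim_{z\to0}\frac{\|\pi_z(g)\one-\one\|_{H_z}}{\|\one\|_{H_z}}=0 .
\]
\end{cor}

We do not control $\sup_g\|\pi_z(g)\|$ as $z\to0$, and we make no claim about Shalom's conjecture. Theorem~\ref{thm:sharp} leaves open the line $\re z=\frac12-\frac1D$.

\subsection{Organisation}

Section~\ref{sec:outline} describes the method and Section~\ref{sec:prelim} fixes notation. Theorem~\ref{thm:automata} is proved in Section~\ref{sec:automata}. Section~\ref{sec:models} reduces Theorem~\ref{thm:strip} to a local problem, which is solved in Sections~\ref{sec:green} and~\ref{sec:riem}. Section~\ref{sec:almost} proves Corollary~\ref{cor:spectral}. Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp} and depends only on Section~\ref{sec:prelim}.

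\section{Outline of the construction}\label{sec:outline}

An automaton started at a vertex of the Cayley graph defines a function on a cone, which we call an atom. Given a basepoint, we measure a function by expanding it in atoms that point away from that basepoint. Each atom is exactly the sum of a point mass and of the atoms one step further on. After a change of basepoint, an atom needs to be re-expanded only near one geodesic, and the coefficients decay geometrically. The growth rate of $\G$ therefore never competes with the damping.

To apply this to $\pi_z$, we must compute $\pi_z(x^{-1})f$ while $x$ moves along a geodesic. On the part of $Z$ left behind, the $L^2$-norm decays because $\re z<\frac12$. On the part ahead, the supremum norm decays because $\re z>0$. The difficulty is to replace this supremum norm by a Hilbert norm, and this needs a notion of smoothness beyond Lipschitz. For a Green metric we use holomorphic functions of the Martin kernel. For a Riemannian metric we use currents on the manifold of geodesics.

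For Theorem~\ref{thm:sharp}, we change the lengths of segments of length $\ell$ by almost the largest amount that strong hyperbolicity allows. We choose the signs of the changes so that they correlate poorly with every coefficient of a uniformly bounded representation.

Several ingredients have antecedents. Atoms resemble the multiplicative functions of Kuhn and Steger on free groups \cite{KS}, which Manara adapted to cone types of surface groups \cite{Man}. Norms depending on a basepoint occur in \cite{PS,Laf,GZ}. The use of holomorphic functions and of differential forms for transfer operators goes back to Ruelle \cite{Rue}, and Lemma~\ref{lem:split} adapts the dyadic argument of Baladi and Tsujii \cite{BT}. The signs in Section~\ref{sec:sharp} are of Bohnenblust--Hille type \cite{BH}, and they are tested as in Pisier's theory of multilinear multipliers \cite{Pis}.

\section{Preliminaries}\label{sec:prelim}

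\subsection{Admissible metrics}

Write $\rho(g)=\rho(e,g)$ and $\overline\G=\G\cup Z$. The Gromov product is $(x|y)_w$, and $(x|y)=(x|y)_e$. The metric $\rho$ is \emph{strongly hyperbolic} with parameter $\eps>0$ if
\begin{equation}\label{eq:strong}
e^{-\eps(x|y)_w}\le e^{-\eps(x|y')_w}+e^{-\eps(y'|y)_w}\qquad\text{for all }w,x,y,y'.
\end{equation}
We use the following facts about admissible metrics, from \cite[Sections 3--6]{NS} and \cite[Sections 1--2]{BHM}.

The metric is $\delta$-hyperbolic for some $\delta$, and the Gromov product extends continuously to $\overline\G$. There is $R_0$ such that $(x|y)_w\le R_0$ whenever $w$ lies on a word geodesic from $x$ to $y$. The visual metric $e^{-\eps(\cdot|\cdot)}$ on $Z$ is Ahlfors regular of dimension $D=h/\eps$, where $h>0$ is the exponential growth rate of $\rho$. With
\[
b_\xi(x)=\rho(x)-2(x|\xi)\qquad(x\in\G,\ \xi\in\overline\G),
\]
formula \eqref{eq:pi} reads $\pi_z(g)f(\xi)=e^{-hz\,b_\xi(g)}f(g^{-1}\xi)$. Both kinds of metric in Theorem~\ref{thm:strip} are admissible, and $h=1$ for a Green metric.

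We use hyperbolicity mostly in the form
\begin{equation}\label{eq:hyp}
(x|y)_w\le A\ \text{ and }\ (y|y')_w>A+\delta\quad\Longrightarrow\quad (x|y')_w\le A+\delta .
\end{equation}
This implication and the next lemma also hold for the word metric.

\begin{lem}\label{lem:count}
For $x,y\in\G$, the set of $w\in\G$ with $(x|y)_w\le A$ and $|\rho(x,w)-n|\le A$ has diameter at most $6A+2\delta$. In particular, its cardinality is bounded independently of $x$, $y$ and $n$.
\end{lem}

\begin{proof}
Such a point has $(w|y)_x=\rho(x,w)-(x|y)_w\ge n-2A$. So any two of them satisfy $(w|w')_x\ge n-2A-\delta$.
\end{proof}

\subsection{Normal forms}

Let $\sigma(g)$ be the shortlex normal form of $g$. It is a geodesic word, and its subwords are normal forms. Put $\Cone(g)=\{y:\sigma(gy)=\sigma(g)\sigma(y)\}$. The language of normal forms is regular \cite[Theorems 2.5.1 and 3.4.5]{ECH}, so the set $\mathcal Q$ of cones is finite. If $q=\Cone(g)$ and $s\in q\cap S$, then $q_s=\Cone(gs)$ depends only on $q$ and $s$, and
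\begin{equation}\label{eq:cone}
q=\{e\}\sqcup\bigsqcup_{s\in q\cap S}s\,q_s .
\end{equation}

\section{Automata: Proof of Theorem \ref{thm:automata}}\label{sec:automata}

In this section, distances $d$, Gromov products and $\delta$ refer to the word metric, and $C$ depends only on $(\G,S)$. Let $(E,T)$ be a damped automaton and $W:E\to F$ a bounded operator into a Hilbert space. Put
\[
a_n=\max_{|y|=n}\|T_y\|,\qquad A(l)=(1+\|W\|)\sum_{0\le n\le l+2\delta+1}a_n .
\]
The function $A$ is bounded.

\begin{prop}\label{prop:atoms}
There is a Hilbert space $\mathcal H$ of functions $\G\to F$ vanishing at infinity, with the following properties.
\begin{enumerate}
\item[(a)] $\|\Phi(x)\|\le CA(|x|)\|\Phi\|$ for $\Phi\in\mathcal H$ and $x\in\G$.
\item[(b)] Left translation by $g$ preserves $\mathcal H$ and has norm at most $CA(|g|)$.
\item[(c)] Let $\Phi:\G\to F$ and $n\ge0$. Suppose that for each $x$ with $|x|=n$ there is $v_x\in E$ such that $\Phi(xy)=WT_yv_x$ for all $y\in\Cone(x)$. Then $\Phi\in\mathcal H$, and
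\[
\|\Phi\|^2\le\sum_{|x|<n}\|\Phi(x)\|^2+\sum_{|x|=n}\|v_x\|^2 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
For $w\in\G$, $q\in\mathcal Q$ and $v\in E$, the \emph{atom} $[w,q,v]$ is the function equal to $WT_{w^{-1}x}v$ at $x\in wq$, and to $0$ elsewhere. By \eqref{eq:cone},
\begin{equation}\label{eq:refine}
[w,q,v]=\one_{\{w\}}Wv+\sum_{s\in q\cap S}[ws,q_s,T_sv].
\end{equation}
Call $(w,q)$ \emph{outgoing from} $o\in\G$ if $(o|x)_w\le\delta$ for all $x\in wq$. Let $\mathcal H_o$ be the space of functions
\begin{equation}\label{eq:expansion}
\Phi=\phi+\sum_{(w,q)\text{ outgoing from }o}[w,q,v_{w,q}],
\end{equation}
where $\phi\in\ell^2(\G;F)$ and $(v_{w,q})$ is square-summable. Let $\|\Phi\|_o^2$ be the infimum of $\|\phi\|^2+\sum\|v_{w,q}\|^2$ over such expansions.

Fix $x$. An outgoing pair with $x\in wq$ has $(o|x)_w\le\delta$, and hence $d(w,x)\le d(o,x)+\delta$. By Lemma~\ref{lem:count}, there are at most $C$ such pairs for each value of $d(w,x)$. So \eqref{eq:expansion} is a finite sum at $x$, and $\|\Phi(x)\|\le CA(d(o,x))\|\Phi\|_o$. It follows that $\mathcal H_o$ is the quotient of a Hilbert space by a closed subspace. Finite expansions are dense in $\mathcal H_o$ and vanish at infinity, so all its elements vanish at infinity.

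Set $\mathcal H=\mathcal H_e$. We have proved (a), and (c) holds because $(x,\Cone(x))$ is outgoing from $e$. Translation by $g$ is an isometry $\mathcal H_e\to\mathcal H_g$. So (b) follows if we show that $\|\Phi\|_o\le CA(d(o,o'))\|\Phi\|_{o'}$ for all $o,o'$.

Let $(w,q)$ be outgoing from $o'$. Starting from $[w,q,v]$, apply \eqref{eq:refine} repeatedly to every atom that is not outgoing from $o$. If an atom at $(w',q')$ is expanded, then some $x\in w'q'$ has $(o|x)_{w'}>\delta$. Since $(w|x)_{w'}=0$, \eqref{eq:hyp} gives $(w|o)_{w'}\le\delta$. Thus every vertex $w'$ that occurs in the process satisfies
\begin{equation}\label{eq:two}
(w|o)_{w'}\le\delta+1\qquad\text{and}\qquad(o'|w')_w\le\delta ,
\end{equation}
the second inequality because $w'\in wq$. In particular
\[
d(w,w')=(w|o)_{w'}+(o|w')_w\le d(o,o')+2\delta+1,
\]
and the process stops. Each $w'$ contributes one term, which is either a point mass or an atom outgoing from $o$. Its coefficient is linear in $v$, of norm at most $(1+\|W\|)a_{d(w,w')}\|v\|$.

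Doing this for every $(w,q)$ converts expansions from $o'$ into expansions from $o$ by a matrix of operators. The rearrangement is legitimate because only finitely many terms are involved at each point. Apply Lemma~\ref{lem:count} to \eqref{eq:two}. The first inequality leaves at most $C$ vertices $w'$ at each distance from a given $w$. The second leaves at most $C$ vertices $w$ at each distance from a given $w'$. So the norms of the entries have row and column sums at most $CA(d(o,o'))$, and Schur's test finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:automata}]
Assume (i), for a representation $\pi$. Let $T_s$ be $r^{-1}$ times the transpose of $\pi(s)$, acting on the dual Hilbert space. This gives (ii).

Assume (ii). The automaton $(E,rT)$ is still damped for some $r>1$. Proposition~\ref{prop:atoms}(c), with $W=\langle\cdot,v'\rangle$ and $n=0$, shows that $r^{|\cdot|}\phi\in\mathcal H$. Evaluation at $e$ is bounded, so this function is a coefficient of the contragredient of the translation representation on $\mathcal H$.
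\end{proof}

\section{Local models}\label{sec:models}

We return to an admissible metric $\rho$, and fix $z$ with $0<\re z<\frac12$. Put $R=R_0+\delta$ and let $m$ be a large integer. A \emph{block} is an element $u\in\G$ with $|u|=m$. A \emph{chain} is a sequence of blocks $u_1,\dots,u_k$ with $|u_1\cdots u_k|=km$, and we write $x_j=u_1\cdots u_j$. The region ahead of a block, seen from its endpoint, is
\[
O_u=\{\xi\in\overline\G:(\xi|u^{-1})\le R\}.
\]

\begin{lem}\label{lem:ahead}
If $|uy|=|u|+|y|$ and $\xi\notin O_u$, then $(y|\xi)\le R$. If $m$ is large and $u_0,u$ is a chain, then $uO_u\subset O_{u_0}$.
\end{lem}

\begin{proof}
Both statements follow from \eqref{eq:hyp}. For the first, $(y|u^{-1})\le R_0$. For the second, $(u_0^{-1}|u)\le R_0$, and $(u|u\xi)=\rho(u)-(\xi|u^{-1})>R$ for $\xi\in O_u$.
\end{proof}

\begin{defn}
A \emph{local model} for $\pi_z$ consists of an integer $m$, a Hilbert space $E$ and, for each chain, bounded operators
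\[
L_k:E\to E\quad(k\ge4),\qquad J_k:E\to L^2(Z)\quad(k\ge3).
\]
We require that $L_k$ depend only on the tuple $(u_{k-3},\dots,u_k)$, that $J_k$ depend only on $(u_{k-2},u_{k-1},u_k)$, and that $\|L_k\cdots L_4\|\le C\theta^k$ for all chains, with $\theta<1$.

A function $f\in L^2(Z)$ is \emph{modelled} if there is $k_0\ge3$ with the following property. For each chain of length $k_0$ there is $v\in E$ such that, for every chain of length $k\ge k_0$ extending it,
\begin{equation}\label{eq:modelled}
\pi_z(x_k^{-1})f=J_kL_k\cdots L_{k_0+1}v\quad\text{on }O_{u_k}\cap Z.
\end{equation}
\end{defn}

\begin{prop}\label{prop:model}
Given a local model, there is a $\pi_z$-invariant Hilbert space $H$, continuously contained in $L^2(Z)$ and containing all modelled functions, on which $\pi_z$ is uniformly bounded and has no non-zero invariant vectors.
\end{prop}

\begin{proof}
We build a damped automaton. A \emph{memory} is a chain $u_1,u_2,u_3$ together with a word $p$ of length less than $m$. Let $E'$ be the sum of one copy of $E\oplus L^2(Z)$ for each memory. On that copy put
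\[
Q(v,\phi)=\one_{O_{u_3}}J_3v+\one_{Z\setminus O_{u_3}}\phi,\qquad W=\pi_z(p^{-1})Q .
\]
If $ps$ has length less than $m$, then $T_s$ only replaces $p$ by $ps$. If $ps$ spells a block $u_4$ and $u_1,\dots,u_4$ is a chain, then $T_s$ changes the memory to $u_2,u_3,u_4$ with the empty word, and acts by
\begin{equation}\label{eq:step}
(v,\phi)\mapsto\big(L_4v,\ \one_{Z\setminus O_{u_4}}\pi_z(u_4^{-1})Q(v,\phi)\big).
\end{equation}
In all other cases $T_s$ vanishes on this copy.

Suppose that $\phi$ vanishes on $O_u$ and that $|uy|=|u|+|y|$. A change of variables and Lemma~\ref{lem:ahead} give
\[
\|\pi_z(y^{-1})\phi\|_2^2=\int e^{-h(1-2\re z)b_\xi(y)}|\phi(\xi)|^2\,\mathrm d\nu(\xi)\le Ce^{-h(1-2\re z)\rho(y)}\|\phi\|_2^2 .
\]
So the maps \eqref{eq:step} are triangular, and the products of both diagonal entries along a chain decay exponentially. If $\theta_1<1$ bounds both rates, then a product of $k$ such maps has norm $O(k\theta_1^k)$. When a geodesic word is read from an arbitrary initial memory, the memory consists of letters of that word after at most $4m$ steps, and from then on the blocks form a chain. Hence $(E',T)$ is damped.

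Let $\mathcal H$ be the space of Proposition~\ref{prop:atoms}, with $F=L^2(Z)$. For $f\in L^2(Z)$ put $\Phi_f(x)=\pi_z(x^{-1})f$, and define
\[
H=\{f:\Phi_f\in\mathcal H\},\qquad\|f\|_H=\|\Phi_f\|_{\mathcal H}.
\]
Evaluations on $\mathcal H$ are continuous. So the $\Phi_f$ form a closed subspace of $\mathcal H$, and the inclusion $H\subset L^2(Z)$ is continuous. Since $\Phi_{\pi_z(g)f}=\Phi_f(g^{-1}\cdot)$, the representation is uniformly bounded on $H$. If $f$ is invariant, then $\Phi_f$ is constant and vanishes at infinity, so $f=0$.

Let $f$ be modelled and let $|x|=k_0m$. Cut $\sigma(x)$ into a chain, and put
\begin{equation}\label{eq:vx}
v_x=\big(v,\ \one_{Z\setminus O_{u_{k_0}}}\pi_z(x^{-1})f\big)
\end{equation}
in the copy indexed by its last three blocks. By \eqref{eq:modelled}, \eqref{eq:step} and induction, the value of $Q$ after the $k$th block is $\pi_z(x_k^{-1})f$. Thus $\Phi_f(xy)=WT_yv_x$ for $y\in\Cone(x)$, and $f\in H$.
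\end{proof}

To prove Theorem~\ref{thm:strip}, it remains to find a local model whose modelled functions include $\one$ and span a dense subspace of $L^2(Z)$.

\section{Green metrics: Proof of Theorem \ref{thm:strip}(a)}\label{sec:green}

Let $\mu$ be the step distribution, and $P\phi(x)=\sum_s\mu(s)\phi(xs)$. Since $\G$ is non-amenable, $G=(I-P)^{-1}$ is bounded on $\ell^2=\ell^2(\G)$. Its kernel is $G(x,y)=G(e,e)e^{-\rho(x,y)}$, so $e^{-\rho}\in\ell^2$. The Martin kernel $M(x,\xi)=e^{-b_\xi(x)}$ equals $G(x,\xi)/G(e,\xi)$ for $\xi\in\G$. For every $\xi\in\overline\G$ it is harmonic in $x$ away from $\xi$, and
\[
M(u^{-1}x,\xi)=M(x,u\xi)M(u^{-1},\xi).
\]
All constants in this section are independent of $m$.

\subsection{Coordinates}

For a block $u$, let
\[
V_u=\{x\in\G:(x|u^{-1})>R+\delta\},\qquad B_u=\{x\in\G:(x|u)\le R+\delta\}.
\]
If $\xi\in O_u$ and $x\in V_u$, then $(x|\xi)\le R+\delta$ by \eqref{eq:hyp}, so $M(x,\xi)\le Ce^{-\rho(x)}$. Hence
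\[
Y_u(\xi)=e^{-2(\xi|u^{-1})}(I-P)\big(\one_{V_u}M(\cdot,\xi)\big)
\]
defines a map $Y_u:O_u\to\ell^2$, bounded by a constant $C_1$. By harmonicity, $Y_u(\xi)$ is supported in $N_u=\{w:(w|u^{-1})\le R'\}$, where $R'=R+\delta+\max_{\operatorname{supp}\mu}\rho$. On $N_u$ we have $e^{\rho(u)}G(e,uw)\le Ce^{-\rho(w)}$. So the functionals
\[
\lambda_u(y)=e^{\rho(u)}\sum_{w\in N_u}G(e,uw)y(w)
\]
are uniformly bounded on $\ell^2$.

\begin{lem}\label{lem:green}
Let $\eta>0$ and let $m$ be large. For each block $u$ there is a kernel $\mathcal E_u$ on $B_u\times\G$, with $|\mathcal E_u(x,w)|\le\eta e^{-\rho(x)-\rho(w)}$, such that for all $\xi\in O_u$,
\[
\lambda_u(Y_u(\xi))=1\qquad\text{and}\qquad M(\cdot,u\xi)=M(\cdot,u)+\mathcal E_uY_u(\xi)\quad\text{on }B_u .
\]
\end{lem}

\begin{proof}
Let $x\in B_u$. Then $(u^{-1}x|u^{-1})=\rho(u)-(x|u)$ is large, so $u^{-1}x\in V_u$. Apply $G$ to the definition of $Y_u(\xi)$ and evaluate at $u^{-1}x$. Since $M(u^{-1},\xi)=e^{-\rho(u)+2(\xi|u^{-1})}$, we get
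\[
M(x,u\xi)=e^{\rho(u)}\sum_{w\in N_u}G(x,uw)Y_u(\xi)(w).
\]
For $x=e$ this is the first identity. The second follows with
\[
\mathcal E_u(x,w)=\one_{N_u}(w)\,e^{\rho(u)}G(e,uw)\big(M(x,uw)-M(x,u)\big).
\]
The last bracket equals $e^{-\rho(x)}(e^{2(x|uw)}-e^{2(x|u)})$. Here $(x|u)\le R+\delta$ and $(u|uw)\ge\rho(u)-R'$. By \eqref{eq:strong}, $(x|uw)-(x|u)\to0$ uniformly as $m\to\infty$.
\end{proof}

\subsection{The model}

Let $E$ be the Hilbert space of power series $a(y)=\sum_{n\ge0}a_n(y,\dots,y)$ on $\ell^2$, where $a_n$ is a symmetric Hilbert--Schmidt $n$-linear form, with
\[
\|a\|_E^2=\sum_n(4C_1)^{2n}\|a_n\|_{HS}^2 .
\]
Write $|a|_\infty=\sup_{\|y\|\le2C_1}|a(y)|$, so that $|a|_\infty\le2\|a\|_E$. For $u=u_k$ define
\[
J_ka(\xi)=e^{2z(\xi|u^{-1})}a(Y_u(\xi))\qquad(\xi\in O_u),
\]
extended by zero.

Now let $u_0=u_{k-1}$ and $\lambda=\lambda_{u_0}$. We have $u\in O_{u_0}$, so $V_{u_0}\subset B_u$. Apply $(I-P)\one_{V_{u_0}}$ to the second identity of Lemma~\ref{lem:green}. This gives
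\begin{equation}\label{eq:proj}
e^{2(u\xi|u_0^{-1})}Y_{u_0}(u\xi)=\kappa+\mathcal EY_u(\xi)\qquad(\xi\in O_u),
\end{equation}
where $\kappa=e^{2(u|u_0^{-1})}Y_{u_0}(u)$ and $\|\mathcal E\|_{HS}\le C\eta$. The value of $\lambda$ on \eqref{eq:proj} is $e^{2(u\xi|u_0^{-1})}$. Define
\[
L_ka(y)=\psi(\mathcal Ey),\qquad\text{where}\quad
\psi(y)=e^{-z\rho(u)}\lambda(\kappa+y)^z\,a\Big(\frac{\kappa+y}{\lambda(\kappa+y)}\Big).
\]

We check that this makes sense. We have $1\le\lambda(\kappa)\le e^{2R}$ and $\|\kappa\|\le C_1\lambda(\kappa)$. So there is a constant $r>0$ such that, for $\|y\|\le r$, we have $|\lambda(y)|\le\frac14$ and the argument of $a$ has norm at most $2C_1$. On this ball $\psi$ is holomorphic, and
\begin{equation}\label{eq:theta}
|\psi|\le\theta|a|_\infty,\qquad\theta=e^{|\operatorname{Im}z|}\max_{|u|=m}\big(2e^{2R-\rho(u)}\big)^{\re z}.
\end{equation}
By Cauchy's estimate and polarisation, the $n$th symmetric Taylor form $\psi_n$ has norm at most $(e/r)^n\theta|a|_\infty$. Summing over an orthonormal basis, we get
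\[
\|\psi_n(\mathcal E\,\cdot,\dots,\mathcal E\,\cdot)\|_{HS}\le\big(e\|\mathcal E\|_{HS}/r\big)^n\theta|a|_\infty .
\]
Take $m$ so large that $4eC_1\|\mathcal E\|_{HS}\le r/2$ and $\theta<1$. Then
\[
\|L_ka\|_E\le2\theta|a|_\infty\qquad\text{and}\qquad|L_ka|_\infty\le\theta|a|_\infty .
\]
So a product of $j$ of these operators has norm at most $4\theta^j$, and we have a local model. By \eqref{eq:proj},
\begin{equation}\label{eq:intertwine}
\pi_z(u_k^{-1})J_{k-1}a=J_kL_ka\quad\text{on }O_{u_k}.
\end{equation}

\subsection{Modelled functions}

We claim that every finite product $f=\prod_iM(g_i,\cdot)^{z_i}$, with $g_i\in\G$ and $z_i\in\mathbb C$, is modelled. By \eqref{eq:intertwine} and Lemma~\ref{lem:ahead}, it suffices to verify \eqref{eq:modelled} for $k=k_0$.

Put $u=u_k$, $w_0=x_{k-1}^{-1}$ and $w_i=w_0g_i$. If $k$ is large, all these points lie in $B_u$, by \eqref{eq:hyp}. For $\xi\in O_u$,
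\begin{equation}\label{eq:initial}
\pi_z(x_k^{-1})f(\xi)=e^{2z(\xi|u^{-1})}\,e^{-z\rho(u)}M(w_0,u\xi)^z\prod_i\Big(\frac{M(w_i,u\xi)}{M(w_0,u\xi)}\Big)^{z_i}.
\end{equation}
By Lemma~\ref{lem:green}, $M(w_i,u\xi)=M(w_i,u)\big(1+l_i(Y_u(\xi))\big)$ for a linear functional $l_i$ of norm at most $C\eta$. Multiplication by $l_i$ has norm at most $4C_1\|l_i\|$ on $E$, and we may assume that this is at most $\frac12$. So complex powers of $1+l_i$ are bounded multipliers of $E$. Hence \eqref{eq:initial} equals $J_ka$ for some $a\in E$, which proves the claim.

These functions span a self-adjoint unital subalgebra of $C(Z)$ that separates points. So they span a dense subspace of $L^2(Z)$. This proves Theorem~\ref{thm:strip}(a). \qed

\section{Riemannian metrics: Proof of Theorem \ref{thm:strip}(b)}\label{sec:riem}

Let $X$ be the universal cover, of dimension $n+1$, and let $\rho(x,y)=\dist(xo,yo)$. Rescaling does not change $\pi_z$, so we assume that the curvature is at most $-1$. Put $t=hz$. We regard $b_\zeta$, for $\zeta\in Z$, as the Busemann function on $X$ vanishing at $o$. By the stable manifold theorem \cite{HPS}, these functions are smooth and depend continuously on $\zeta$ in $C^\infty(X)$. Orient $X$, and let $\sgn:\G\to\{\pm1\}$ be the orientation character.

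\subsection{Transversals}

Given a chain, put $x_{-1}=x_0=e$. Let $c_j$ be the point of $[x_{j-1}o,x_{j+1}o]$ nearest to $x_jo$, and let $v_j$ be the unit tangent vector of this segment at $c_j$. Let $\Sigma_j$ be the image under $\exp_{c_j}$ of the ball of radius $r$ in $v_j^\perp$, where $r<1$ is a small constant.

We identify $\Sigma_j$ with the ball $B\subset\mathbb R^n$ of radius $r$ by an orthonormal frame. We take this frame to be the $x_j$-translate of a frame that depends only on $(u_j,u_{j+1})$ and completes $x_j^{-1}v_j$ to a positive basis. Note that $c_0=o$.

\begin{lem}\label{lem:geom}
There are $c,C>0$ such that the following hold for all large $m$, with $\eta=e^{-cm}$.
\begin{enumerate}
\item[(i)] For $a\in\Sigma_{j-1}$ and $a'\in\Sigma_{j+1}$, the segment $[a,a']$ meets $\Sigma_j$ in a single point $F_j(a,a')$. The map $F_j:B^2\to B$ is smooth, with $|F_j|\le\eta$ and $\|DF_j\|\le\eta$.
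\item[(ii)] The maps $p_1(a,a')=(a,F_j(a,a'))$ and $p_2(a,a')=(F_j(a,a'),a')$ are diffeomorphisms onto open subsets of $B^2$. Their inverses have derivative at most $e^{Cm}$.
\item[(iii)] For $\zeta\in x_kO_{u_k}\cap Z$ and $i<j<k$, every ray from $\Sigma_i$ to $\zeta$ meets $\Sigma_j$ once, within $\eta$ of its centre. The resulting map $F_\zeta:\Sigma_{k-2}\to\Sigma_{k-1}$ satisfies $\|DF_\zeta\|\le\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
By the Morse lemma, $c_j$ is at bounded distance from $x_jo$. Consecutive points $x_jo$ are at distance comparable to $m$. In (iii), $(e|\zeta)_{x_k}$ is bounded by \eqref{eq:hyp}. So each geodesic in (i) or (iii) passes at bounded distance from $x_{j-1}o$ and then from $x_{j+1}o$. By comparison with the hyperbolic plane, it has a tangent vector that is exponentially close in $m$ to $v_j$. It therefore crosses $\Sigma_j$ exactly once, transversally and exponentially close to $c_j$.

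Normal Jacobi fields satisfy $|\mathcal J|''\ge|\mathcal J|$. So a field that is bounded at both ends of the segment, or along the whole ray, is exponentially small at $\Sigma_j$. This proves (i) and (iii).

The vectors $v_{j-1}$ and $-v_{j+1}$ point at $x_jo$. So for small $r$ and large $m$, the geodesic through $a$ and $a'$ is nearly orthogonal to $\Sigma_{j\pm1}$, and meets each of them only once. Any two of its three crossing points then determine the third smoothly. The derivative bound in (ii) follows from the lower curvature bound, since the lengths involved are $O(m)$.
\end{proof}

\subsection{The operators}

We regard $B^2$ as a subset of the torus $\mathbb T^{2n}=(\mathbb R/2\pi\mathbb Z)^{2n}$. The state after $k$ blocks will be an $n$-form on $\Sigma_{k-2}\times\Sigma_{k-1}=B^2$, which is a chart for the manifold of geodesics. Fix $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ on $\frac12B$.

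For $k\ge3$, let $F=F_{k-2}$ and let $p_1,p_2$ be the associated maps. For a smooth $n$-form $\omega$ on $\mathbb T^{2n}$, define
\[
L_k\omega=(p_2)_*(w\,p_1^*\omega),\qquad w(a,a')=\sgn(u_{k-2})\chi(a)\chi(a')e^{-t\dist(a,F(a,a'))}.
\]
For $\xi\in O_{u_k}\cap Z$ and $\zeta=x_k\xi$, define
\[
J_k\omega(\xi)=\int_B\chi(a)\,e^{-t(b_\zeta(a)-b_\zeta(x_ko))}\,(\mathrm{id},F_\zeta)^*\omega ,
\]
and extend by zero. These operators depend only on the permitted blocks, so for fixed $m$ there are finitely many of them. Take $m$ so large that $|w|\le\frac12$ and $\eta\le r/12$.

We use forms rather than functions because no Jacobian then appears in the following estimate.

\begin{lem}\label{lem:weak}
$\|L_k\cdots L_{j+1}\omega\|_{L^1}\le C2^{-(k-j)}\|\omega\|_{L^\infty}$ for smooth $\omega$.
\end{lem}

\begin{proof}
Fix $(q_{j-2},q_{k-1})\in B^2$. By the contraction principle in the maximum norm, the equations $q_i=F_i(q_{i-1},q_{i+1})$, $j-1\le i\le k-2$, have a unique solution. Each $q_i$ is a smooth $1$-Lipschitz function of $(q_{j-2},q_{k-1})$.

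Put $P_1=(q_{j-2},q_{j-1})$ and $P_2=(q_{k-2},q_{k-1})$. By Lemma~\ref{lem:geom}(ii) these maps are diffeomorphisms onto their images, and $L_k\cdots L_{j+1}\omega=(P_2)_*(\tilde wP_1^*\omega)$ with $|\tilde w|\le2^{-(k-j)}$. For any $n$-form $\omega'$,
\[
\Big|\int L_k\cdots L_{j+1}\omega\wedge\omega'\Big|\le\int_{B^2}|\tilde w|\,|P_1^*\omega\wedge P_2^*\omega'|\le C2^{-(k-j)}\|\omega\|_\infty\|\omega'\|_\infty .\qedhere
\]
\end{proof}

\subsection{The Hilbert space}

Define the \emph{level} of a frequency $(\alpha,\beta)\in\mathbb Z^n\times\mathbb Z^n$ to be $\lfloor\log_2(1+|\beta|)\rfloor$ if $|\beta|\ge|\alpha|$, and $-\lfloor\log_2(1+|\alpha|)\rfloor$ otherwise. Let $\Pi_i$ be the Fourier projection onto level $i\in\mathbb Z$, acting on the coefficients of forms. Let $E$ be the completion of the smooth $n$-forms in the norm
\[
\|\omega\|_E^2=\sum_{i\in\mathbb Z}2^{2Ni}\|\Pi_i\omega\|_{L^2}^2 .
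\]

\begin{lem}\label{lem:split}
There is $N>n$ such that, for all large $m$, we can write $L_k=K_k+S_k$, where $\|K_k\|_{E\to E}\le\frac12$ and $S_k$ has a smooth kernel.
\end{lem}

\begin{proof}
Choose the integer $d$ with $6\eta\le2^{-d}<12\eta$, and let
\[
K_k=\sum_{l\ge d}\sum_{i\in\mathbb Z}\Pi_{i-l}L_k\Pi_i .
\]
By Lemma~\ref{lem:geom}(ii), $\|L_k\|_{L^2\to L^2}\le e^{C'm}$, with $C'$ independent of $m$. By orthogonality, the inner sum has norm at most $2^{-Nl}e^{C'm}$ on $E$. So $\|K_k\|\le2(12\eta)^Ne^{C'm}$, which is at most $\frac12$ if $N>C'/c$ and $m$ is large.

The matrix entries of $L_k$ from $(\alpha,\beta)$ to $(\alpha',\beta')$ are integrals over $B^2$ with fixed smooth compactly supported amplitudes, and with phase
\[
\alpha\cdot a+(\beta-\alpha')\cdot F(a,a')-\beta'\cdot a' .
\]
The operator $S_k=L_k-K_k$ keeps the entries whose levels satisfy $i'\ge i-d+1$. Let $\Omega$ be the largest of $|\alpha|,|\beta|,|\alpha'|,|\beta'|$. We claim that for these entries, when $\Omega$ is large,
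\[
\max(|\alpha|,|\beta'|)\ge2^{-d-1}\Omega .
\]
This is clear if $\Omega$ is $|\alpha|$ or $|\beta'|$, so assume it is neither. If $\Omega=|\beta|$, then $2^i>\Omega/2$, so $i'>0$ and $1+|\beta'|\ge2^{i'}>2^{-d}\Omega$. If $\Omega=|\alpha'|$, then $2^{-i'}>\Omega/2$, so $i<0$ and $1+|\alpha|\ge2^{-i}>2^{-d}\Omega$. This proves the claim.

The gradient of the phase therefore has norm at least $3\eta\Omega-2\eta\Omega=\eta\Omega$, while its higher derivatives are $O(\Omega)$. Integration by parts shows that the entries of $S_k$ decay faster than any power of $\Omega$.
\end{proof}

Expand $L_k\cdots L_4$ according to the first and the last factor at which $S$ is chosen. Apart from $K_k\cdots K_4$ and the terms with a single $S$, this gives the terms
\[
K_k\cdots K_{j+1}\,S_j\,(L_{j-1}\cdots L_{i+1})\,S_i\,K_{i-1}\cdots K_4\qquad(i<j).
\]
The operator $S_i$ has smooth values and is bounded from $E$ to $L^\infty$, and $S_j$ is bounded from $L^1$ to $E$. By Lemmas~\ref{lem:weak} and~\ref{lem:split}, every term has norm $O(2^{-k})$. Hence $\|L_k\cdots L_4\|=O(k^22^{-k})$.

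Next, the values of $J_k$ on Fourier modes are bounded, uniformly in $\xi$. When $|\alpha|>|\beta|$, the phase $\alpha\cdot a+\beta\cdot F_\zeta(a)$ has gradient at least $|\alpha|/2$. In that region the values decay rapidly, again uniformly in $\xi$, because $b_\zeta$ and $F_\zeta$ range over compact families of smooth maps. Since $N>n$, it follows that $J_k:E\to L^\infty(Z)$ is bounded. We have constructed a local model.

\subsection{Modelled functions}

Identify $Z$ with the unit sphere at $o$, and let $f$ be a smooth function on this sphere. For $q_1\in\Sigma_1$, let $\varphi(q_1)$ be the value of $f$ at the endpoint of the ray from $o$ through $q_1$. Let $(\delta_l)$ be a smooth approximate identity at $0\in B$, with shrinking supports. On $\Sigma_0\times\Sigma_1$ put
\[
\omega_l=\chi(q_1)\varphi(q_1)\,\delta_l(q_0)\,\mathrm dq_0 .
\]
The Fourier coefficients of $\omega_l$ converge as $l\to\infty$. They decay rapidly in $\beta$, uniformly in $\alpha$ and $l$. So $\omega_l$ converges in $E$ to some $\omega$.

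Let $\xi\in O_{u_k}\cap Z$ and $\zeta=x_k\xi$. The maps $p_2p_1^{-1}$ are changes of chart on the manifold of geodesics. So $J_kL_k\cdots L_3\omega_l(\xi)$ is an integral over the rays from $\Sigma_0$ to $\zeta$, and we parametrise these rays by their initial point $q_0$.

The map $q_0\mapsto q_{k-2}$ is a holonomy of the flow of $-\nabla b_\zeta$, so in our charts its Jacobian has sign $\sgn(x_{k-2})$. This cancels the signs in the weights $w$. For large $l$ all the cut-offs equal $1$, by Lemma~\ref{lem:geom}(iii). The lengths add up to $b_\zeta(q_0)-b_\zeta(q_{k-2})$. Therefore
\[
J_kL_k\cdots L_3\omega_l(\xi)=\int_B\delta_l(q_0)\,\varphi(q_1)\,e^{-t(b_\zeta(q_0)-b_\zeta(x_ko))}\,\mathrm dq_0 ,
\]
where $q_1$ is the point at which the ray crosses $\Sigma_1$. As $l\to\infty$, this tends to $e^{tb_\zeta(x_ko)}f(\zeta)=\pi_z(x_k^{-1})f(\xi)$.

So $f$ is modelled, with $k_0=3$ and $v=L_3\omega$. These functions include $\one$ and are dense in $L^2(Z)$. This proves Theorem~\ref{thm:strip}(b). \qed

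\section{Almost invariant vectors: Proof of Corollary \ref{cor:spectral}}\label{sec:almost}

By \eqref{eq:theta}, a single $m$ works in Section~\ref{sec:green} for all real $z\in(0,\frac14]$. The operators $T_s$ and $W$ in the proof of Proposition~\ref{prop:model} are then bounded uniformly in $z$. So $A(l)$ is bounded uniformly in $z$, for each $l$. Proposition~\ref{prop:atoms}(b) gives $\sup_z\|\pi_z(g)\|<\infty$, and Proposition~\ref{prop:atoms}(a) at $x=e$ gives $\inf_z\|\one\|_{H_z}>0$.

Let $f_z=\pi_z(g)\one-\one=M(g,\cdot)^z-\one$. This function is modelled, with $k_0$ independent of $z$. As $z\to0$, the two elements of $E$ that \eqref{eq:initial} assigns to $M(g,\cdot)^z$ and to $\one$ both converge to the constant $1$. Also $f_z\to0$ uniformly. So the vectors \eqref{eq:vx} for $f_z$ tend to zero, and Proposition~\ref{prop:atoms}(c) gives $\|f_z\|_{H_z}\to0$. There are no non-zero invariant vectors, by Proposition~\ref{prop:model}. \qed

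\section{Optimality of the Sobolev range: Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\subsection{Perturbing a metric}

Four points can be split into two pairs in three ways. Let $S_1\ge S_2\ge S_3$ be the corresponding sums of two distances, and put
\[
\Delta=\tfrac12(S_1-S_2),\qquad L=\tfrac12(S_1-S_3).
\]
If $p_1\le p_2\le p_3$ are the Gromov products of three of the points at the fourth, then $\Delta=p_2-p_1$ and $L=p_3-p_1$. Condition \eqref{eq:strong} says that $e^{-\eps\Delta}+e^{-\eps L}\ge1$, and it follows from $\eps\Delta e^{\eps L}\le1$.

Fix $\eps>0$. Call a left-invariant metric on $\G$ \emph{tame} if it is quasi-isometric to a word metric and, for some $\eps'>\eps$,
\[
\inf_{w\ne x,y}(x|y)_w>0,\qquad\sup\eps\Delta e^{\eps L}<1,\qquad\sup\Delta e^{\eps'L}<\infty .
\]
The suprema are over all quadruples. A tame metric is admissible with parameter~$\eps$.

Let $\rho$ be tame and let $A>0$. Let $\vartheta$ be the piecewise linear function equal to $1$ on $[0,A]$ and to $0$ on $[A+1,\infty)$, and put $\alpha_{a,b}(x)=\vartheta((x|b)_a)$. Let $\ell$ be large, and let $f:\G\to[-1,1]$ be supported in the annulus $\{u:|\rho(u)-\ell|\le1\}$. Define
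\begin{gather*}
V(x,y)=\sum_{a,b\in\G}\big(f(a^{-1}b)+f(b^{-1}a)\big)\alpha_{a,b}(x)\alpha_{b,a}(y),\\
\rho'=\rho+\tau V,\qquad\tau=\ell^{-2}e^{-\eps\ell}.
\end{gather*}
Constants below may depend on $\rho$ and $A$, but not on $\ell$ or $f$. We only consider pairs with $|\rho(a,b)-\ell|\le1$.

If $\alpha_{a,b}(x)\alpha_{b,a}(y)\ne0$, then $(x|y)_a$ and $(x|y)_b$ are bounded by \eqref{eq:hyp}, and
\begin{equation}\label{eq:aligned}
\rho(x,y)=\rho(x,a)+\ell+\rho(b,y)+O(1).
\end{equation}
By Lemma~\ref{lem:count}, there are $O(1)$ such pairs for each value of $\lfloor\rho(x,a)\rfloor$, or of $\lfloor\rho(b,y)\rfloor$. In particular $V$ is a finite sum. It is symmetric and invariant, and $V(x,x)=0$. We also have
\begin{equation}\label{eq:holder}
|\alpha_{a,b}(x)-\alpha_{a,b}(x')|\le Ce^{-\eps'(x|x')_a}.
\end{equation}
Indeed, we may assume that $(x|b)_a\le A+1$ and that $(x|x')_a$ is large. Then the quadruple $a,b,x,x'$ has $\Delta=|(x|b)_a-(x'|b)_a|$ and $L\ge(x|x')_a-A-1$.

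\begin{lem}\label{lem:V}
\begin{enumerate}
\item[(i)] Let $\square=V(x,y)-V(x',y)-V(x,y')+V(x',y')$, and let $L$ refer to the quadruple $x,x',y,y'$. Then $|\square|\le C(\ell+L)$. If $\rho(x,x')+\rho(y,y')=S_3$, then
\[
|\square|\le C(1+|L-\ell|)e^{-\eps'(L-\ell)^+}.
\]
\item[(ii)] There are real numbers $c_x(u,g)$, independent of $f$, such that
\[
V(x,g)-V(x,e)=\sum_uf(u)c_x(u,g),\qquad\sum_u|c_x(u,g)|\le C(1+\rho(g)).
\]
\item[(iii)] For $g$ in the annulus with $(x|g)\le A$, we have $c_x(g,g)\ge1-n_x(g)$, where $n_x\ge0$ and $\sum_gn_x(g)\le C\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The pair $(a,b)$ contributes at most $2|\alpha_{a,b}(x)-\alpha_{a,b}(x')|\,|\alpha_{b,a}(y)-\alpha_{b,a}(y')|$. By symmetry, it suffices to sum over the pairs with $\alpha_{a,b}(x)\alpha_{b,a}(y)\ne0$. Put
\[
i=\rho(x,a)-(x'|y)_x,\qquad j=\rho(y,b)-(y'|x)_y .
\]
Since $\rho(a,x')\ge\rho(x',y)-\rho(a,y)$ and $(x|y)_a=O(1)$, we have $(x|x')_a\ge i-O(1)$. Likewise $(y|y')_b\ge j-O(1)$. By \eqref{eq:aligned}, $i+j=L_0-\ell+O(1)$, where
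\[
2L_0=\rho(x',y)+\rho(x,y')-\rho(x,x')-\rho(y,y').
\]
By \eqref{eq:holder} each term is at most $Ce^{-\eps'(i^++j^+)}$, and there are $O(1)$ terms for each $\lfloor i\rfloor$. So the sum is at most $C(1+|L_0-\ell|)e^{-\eps'(L_0-\ell)^+}$. We always have $|L_0|\le L$, and $L_0\ge L-\delta$ in the second case.

(ii) Let $c_x(u,g)$ be the sum of the terms $\alpha_{a,b}(x)(\alpha_{b,a}(g)-\alpha_{b,a}(e))$ over $a^{-1}b=u$, plus their sum over $b^{-1}a=u$. A non-zero term has $\alpha_{a,b}(x)\alpha_{b,a}(y)\ne0$ for some $y\in\{e,g\}$. By \eqref{eq:holder}, it has modulus at most $Ce^{-\eps'(\rho(b,y)-\rho(g))^+}$. Now sum over $\lfloor\rho(b,y)\rfloor$.

(iii) The pair $(e,g)$ contributes $1$ to $c_x(g,g)$. Let $-n_x(g)$ be the sum of the negative terms. A negative term has $\alpha_{a,b}(x)\alpha_{b,a}(e)\ne0$ and modulus at most $Ce^{-\eps'(\rho(b)-\ell)^+}$. Each pair $(a,b)$ occurs at most twice as $g$ varies, so the total is $O(\ell)$.
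\end{proof}

\begin{lem}\label{lem:tame}
If $\ell$ is large, then $\rho'$ is tame. As $\ell\to\infty$, we have $\rho'/\rho\to1$ uniformly off the diagonal, and $\sup_{x\in\G}|b'_x(g)-b_x(g)|\to0$ for each $g$. All of this is uniform in $f$.
\end{lem}

\begin{proof}
Primes denote quantities for $\rho'$. The last limit follows from Lemma~\ref{lem:V}(ii). Lemma~\ref{lem:V}(i), for the quadruple $x,w,y,w$, gives
\[
|(x|y)'_w-(x|y)_w|\le C\tau\big(\ell+(x|y)_w\big).
\]
This gives the first condition of tameness, and hence the triangle inequality. Taking $x=y$ gives $\rho'/\rho\to1$.

Fix $\eps<\eps'''<\eps''<\eps'$. For any quadruple, the differences of the three sums change by at most $C\tau(\ell+L)$. So $L'\le L+C\tau(\ell+L)$. We claim that
\[
\Delta'\le\Delta+C\ell^{-1}e^{-\eps\min(L,\ell)-\eps''(L-\ell)^+}.
\]
If the smallest sum remains smallest, this follows from the second bound in Lemma~\ref{lem:V}(i). Otherwise $L-\Delta\le C\tau(\ell+L)$. Then $L=O(1)$ and $\Delta'\le\Delta+C\tau\ell$, so the claim holds again.

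For $L\le\ell^2$ we conclude that $\eps\Delta'e^{\eps L'}\le\eps\Delta e^{\eps L}+o(1)$. For $L\ge\ell^2$ we have $L'\le(1+o(1))L$ and $\Delta'\le Ce^{-\eps''(1-o(1))L}$, so $\Delta'e^{\eps'''L'}=o(1)$. These estimates give the other two conditions of tameness.
\end{proof}

\subsection{Choosing the signs}

\begin{prop}\label{prop:signs}
Let $\rho$ be tame, with growth rate $h>4\eps$, and let $k\ge2$. There are $p\ge0$ and an open set $U\subset\overline\G$ meeting $Z$ with the following property, where $A=p+1$. For arbitrarily large $\ell$, there are a function $f$ as above and an integer $N\ge e^{(1-1/k)h\ell/k}$ such that:
\begin{enumerate}
\item[(a)] every Hilbert space representation $\pi$ bounded by $c$ satisfies
\[
\Big\|\sum_gf(g)\pi(g)\Big\|\le c^kN^{(k+1)/2};
\]
\item[(b)] for all $x\in U\cap\G$ and all $t\in\mathbb C$ with $\frac1k\le|t|\le k$,
\[
\re\Big(-\frac1t\sum_gf(g)\,e^{-t(b'_x(g)-\ell+2p)}\Big)\ge\frac12\tau N^k .
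\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: many freely composable elements.} By compactness, there is $(\xi^+,\xi^-)\in\overline\G^2$ such that, for each of its neighbourhoods, the set of $w$ with $(w,w^{-1})$ in that neighbourhood has upper growth rate $h$. Both points lie in $Z$. Replacing $w$ by $aw$ replaces the pair by $(a\xi^+,\xi^-)$, so we may assume that $\xi^+\ne\xi^-$.

Put $p=(\xi^+|\xi^-)$ and $\gamma=1/(100k^2)$. Choose open neighbourhoods $U$ of $\xi^-$ and $U^+$ of $\xi^+$ such that $|(x|y)-p|\le\gamma$ on $U\times U^+$. Choose a compact neighbourhood $U_0\subset U^+$ of $\xi^+$.

For arbitrarily large $r$ there is a set $W\subset U_0\cap\G$, of cardinality $N\ge e^{(1-1/k)hr}$, with $W^{-1}\subset U$ and $|\rho(w)-r|\le\gamma$ on $W$. By discarding elements at the cost of a constant factor, we can also arrange that $N$ is a power of $2$, and that distinct points of $W$ are more than $6A+2\delta$ apart.

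For $w\in W$ and $y\in U^+$ we have $(w|wy)=\rho(w)-(w^{-1}|y)\ge r-p-1$. So $wU^+\subset U^+$ when $r$ is large. Put $\ell=kr-2(k-1)p$. Every product $g=w_1\cdots w_k$ of elements of $W$ lies in $U^+$ and satisfies
\[
|\rho(g)-\ell|\le3k\gamma,\qquad|\beta_x(g)|\le3k\gamma\quad(x\in U),
\]
where $\beta_x(g)=b_x(g)-\ell+2p$. Since $(e|g)_{w_1}\le A$, Lemma~\ref{lem:count} shows that $g$ determines $w_1$, and then all the $w_i$ in turn. So there are $N^k$ distinct products.

\emph{Step 2: proof of (a).} Let $\mathsf H$ be a Hadamard matrix indexed by $W$. Its entries are $\pm1$ and its norm is $\sqrt N$. Let $\epsilon_i(w)$, for $1\le i\le k$ and $w\in W$, be independent uniform signs. Put
\[
f(w_1\cdots w_k)=\prod_{i=1}^k\epsilon_i(w_i)\prod_{i=1}^{k-1}\mathsf H(w_i,w_{i+1}),
\]
and $f=0$ elsewhere. Let $D_i$ be the diagonal operator matrix with entries $\epsilon_i(w)\pi(w)$. Then $\sum f(g)\pi(g)$ is the sum of the entries of $D_1\mathsf HD_2\cdots\mathsf HD_k$. Its norm is therefore at most $N\cdot c^kN^{(k-1)/2}$, for every choice of signs.

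\emph{Step 3: proof of (b).} Constants may now depend on $k$. By Lemma~\ref{lem:V}(ii), the sum in (b) equals $Y_1-t\tau Y_2+O(\tau^2\ell^2N^k)$, where
\[
Y_1=\sum_gf(g)e^{-t\beta_x(g)},\qquad Y_2=\sum_{g,u}f(g)f(u)e^{-t\beta_x(g)}c_x(u,g).
\]
The random variables $f(g)$ are orthonormal, and $|t\beta_x(g)|\le0.03$. So $\|Y_1\|_2\le2N^{k/2}$, and Lemma~\ref{lem:V}(iii) gives $\re\mathbb EY_2\ge0.9N^k-O(\ell)$.

Expand $Y_2$ in monomials in the signs. A non-constant monomial of the form $\pm f(g)f(u)$ restricts some factor $w_i$ of $g$ to two values. So its coefficient is $O(\ell N^{k-1})$, by Lemma~\ref{lem:V}(ii). The sum of the moduli of all the coefficients is $O(\ell N^k)$. Hence $\|Y_2-\mathbb EY_2\|_2=O(\ell N^{k-1/2})$.

It remains to treat all $(x,t)$ at once. If $(x|x')\ge5\ell$, then tameness and Lemma~\ref{lem:V}(i) give $|b'_x(g)-b'_{x'}(g)|=o(\tau)$ on the annulus. Classify $x$ by the first $C\ell$ letters of $\sigma(x)$, and $t$ by a grid of mesh $\tau^2$. This gives a set $\mathcal N$ of $e^{O(\ell)}$ pairs $(x,t)$, independent of the signs, on which the expression in (b) takes all its values up to an error $o(\tau N^k)$.

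By Bonami's inequality \cite{Bon}, a polynomial $Y$ of degree at most $2k$ in independent signs satisfies $\|Y\|_q\le q^k\|Y\|_2$ for $q\ge2$. Taking $q=\ell$, we obtain $\mathbb E\max_{\mathcal N}|Y|\le C\ell^k\max_{\mathcal N}\|Y\|_2$ for any such family of polynomials. So some choice of signs satisfies, throughout $\mathcal N$,
\[
|Y_1|\le C\ell^kN^{k/2},\qquad|Y_2-\mathbb EY_2|\le C\ell^{k+1}N^{k-1/2}.
\]
Since $N^{k/2}\ge e^{h\ell/4}$ and $h>4\eps$, the first bound is $o(\tau N^k)$. The second is $o(N^k)$. As $\tau\ell^2\to0$, the expression in (b) is at least $(0.9-o(1))\tau N^k$.
\end{proof}

\subsection{The limiting metric}

Let $\rho_0$ be an admissible metric with parameter $\eps_0$, for instance a Green metric. From $e^{-\eps_0\Delta}+e^{-\eps_0L}\ge1$ and $\Delta\le L$ we get $\eps_0\Delta\le2e^{-\eps_0L}$. Let $\rho_1=\rho_0+1$ off the diagonal. This leaves $\Delta$ and $L$ unchanged for four distinct points, and $\Delta=0$ for all other quadruples. So $\rho_1$ is tame whenever $\eps\le\eps_0/4$. Fix any such $\eps$ with $8\eps<h_1$, where $h_k$ denotes the growth rate of $\rho_k$.

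For $k\ge2$, obtain $\rho_k$ from $\rho_{k-1}$ by Proposition~\ref{prop:signs}, with data $p_k$, $U_k$, $\ell_k$, $\tau_k$, $f_k$, $N_k$. The set $U_k$ is chosen before $\ell_k$. Finitely many of its translates cover $Z$. So the formula for $\mathrm dg_*\nu/\mathrm d\nu$ gives $\nu_k>0$ such that $\nu(U_k\cap Z)\ge\nu_k$ for every admissible metric between $\frac12\rho_1$ and $2\rho_1$. By Lemma~\ref{lem:tame}, we can take $\ell_k$ so large that:
\begin{itemize}
\item $\rho_k$ is tame and $|\rho_k/\rho_{k-1}-1|\le4^{-k}$;
\item for each $j<k$, passing from $\rho_{k-1}$ to $\rho_k$ changes the expression in (b) of step $j$ by at most $4^{-k}\tau_jN_j^j$;
\item $\ell_k\ge k^2+k\log(1/\nu_k)$.
\end{itemize}
All the metrics lie between $\frac12\rho_1$ and $2\rho_1$. So $h_k>4\eps$, and the induction continues.

The limit $\rho$ satisfies $\eps\Delta e^{\eps L}\le1$, so it is admissible with parameter $\eps$. Its growth rate is $h=\lim h_k$. Its dimension satisfies $D\ge h_1/(2\eps)$, which is as large as we wish. For every $k$, inequality (b) holds for $\rho$ with $\frac14$ in place of $\frac12$. By continuity it also holds at the points of $U_k\cap Z$.

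Suppose that $0<\re z<\frac12$ and that $\pi_z$ has a uniform structure $H$, with bound $c$. Put $t=hz$ and let $k$ be large. Integrate (b) over $U_k\cap Z$, and use (a) together with the continuous inclusion $H\subset L^1(Z)$. This gives
\[
\tfrac14|t|\,\nu_k\tau_kN_k^k\,e^{-\ell_k\re t}\le\Big\|\sum_gf_k(g)\pi_z(g)\one\Big\|_{L^1}\le C_H\,c^kN_k^{(k+1)/2}.
\]
Take logarithms and divide by $\ell_k$:
\[
\tfrac12\big(1-\tfrac1k\big)^2h_{k-1}\le\eps+h\re z+o(1).
\]
Letting $k\to\infty$, we obtain $\re z\ge\frac12-\frac\eps h=\frac12-\frac1D$. This proves Theorem~\ref{thm:sharp}. \qed

\begin{thebibliography}{99}

\bibitem{ACD} F.~Astengo, M.~Cowling and B.~Di Blasio, \emph{The Cayley transform and uniformly bounded representations}, J. Funct. Anal. 213 (2004).

\bibitem{BM} U.~Bader and R.~Muchnik, \emph{Boundary unitary representations---irreducibility and rigidity}, J. Mod. Dyn. 5 (2011).

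\bibitem{BT} V.~Baladi and M.~Tsujii, \emph{Anisotropic H\"older and Sobolev spaces for hyperbolic diffeomorphisms}, Ann. Inst. Fourier 57 (2007).

\bibitem{BHM} S.~Blach\`ere, P.~Ha\"{\i}ssinsky and P.~Mathieu, \emph{Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{BH} H.~F.~Bohnenblust and E.~Hille, \emph{On the absolute convergence of Dirichlet series}, Ann. of Math. 32 (1931).

\bibitem{Bon} A.~Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier 20 (1970).

\bibitem{BS} K.~Boucher and J.~\v{S}pakula, \emph{Sobolev spaces and uniform boundary representations}, arXiv:2306.09999.

\bibitem{BS2} K.~Boucher and J.~\v{S}pakula, \emph{Boundary representations of hyperbolic groups: the log-Sobolev case}, arXiv:2408.06446.

\bibitem{BP} A.~Boyer and J.-C.~Picaud, \emph{Riesz operators and some spherical representations for hyperbolic groups}, arXiv:2201.00077.

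\bibitem{Cow} M.~Cowling, \emph{Unitary and uniformly bounded representations of some simple Lie groups}, in Harmonic Analysis and Group Representations, Liguori, 1982.

\bibitem{ECH} D.~Epstein, J.~Cannon, D.~Holt, S.~Levy, M.~Paterson and W.~Thurston, \emph{Word Processing in Groups}, Jones and Bartlett, 1992.

\bibitem{FTP} A.~Fig\`a-Talamanca and M.~Picardello, \emph{Harmonic Analysis on Free Groups}, Marcel Dekker, 1983.

\bibitem{GZ} C.~Gartland and T.~Zheng, \emph{Uniformly Lipschitz hyperbolic group actions on $\ell^p$}, arXiv:2609.30583.

\bibitem{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant Manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{KS} M.~G.~Kuhn and T.~Steger, \emph{Free group representations from vector-valued multiplicative functions, I}, Israel J. Math. 144 (2004).

\bibitem{KuSt} R.~A.~Kunze and E.~M.~Stein, \emph{Uniformly bounded representations and harmonic analysis of the $2\times2$ real unimodular group}, Amer. J. Math. 82 (1960).

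\bibitem{Laf} V.~Lafforgue, \emph{Un renforcement de la propri\'et\'e (T)}, Duke Math. J. 143 (2008).

\bibitem{Man} E.~Manara, \emph{Multiplicative representations of surface groups}, PhD thesis, Universit\`a di Milano-Bicocca.

\bibitem{MZ} A.~M.~Mantero and A.~Zappa, \emph{The Poisson transform and representations of a free group}, J. Funct. Anal. 51 (1983).

\bibitem{NS} B.~Nica and J.~\v{S}pakula, \emph{Strong hyperbolicity}, Groups Geom. Dyn. 10 (2016).

\bibitem{Nis} S.~Nishikawa, \emph{$\mathrm{Sp}(n,1)$ admits a proper $1$-cocycle for a uniformly bounded representation}, preprint, 2020.

\bibitem{Oz} N.~Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. 2 (2008).

\bibitem{Pis} G.~Pisier, \emph{Are unitarizable groups amenable?}, in Infinite Groups: Geometric, Combinatorial and Dynamical Aspects, Progr. Math. 248, Birkh\"auser, 2005.

\bibitem{PS} T.~Pytlik and R.~Szwarc, \emph{An analytic family of uniformly bounded representations of free groups}, Acta Math. 157 (1986).

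\bibitem{Rue} D.~Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. 34 (1976).

\end{thebibliography}
\end{document}
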